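\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Hausdorff dimension of reducible self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a formula for the Hausdorff dimension of self-affine sets in $\R^d$ whose linear parts are block triangular, with any number of blocks and any pattern of shears. We assume that the matrices generate a large enough group within their pattern, and that the factor systems satisfy the strong open set condition once repeated maps are identified. No domination is assumed. Falconer's formula for Zariski dense systems and the Das--Simmons theory of diagonal sponges are the two extreme cases. With one invariant subspace we obtain an explicit formula and show that there is no dimension gap. Without repeated maps the answer is the affinity dimension, which applies to fractal interpolation surfaces over conformal and non-conformal triangulations. The main tool is a bound, with subexponential loss, for the mass that an arbitrary measure gives to a box produced by a reducible random matrix product.
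\end{abstract}

\maketitle

\section{Introduction and Statements}

\subsection{Historical background}
Let $\cI=\{f_i(x)=M_ix+a_i\}_{i\in\mathcal S}$ be an iterated function system (IFS) of finitely many invertible affine contractions of $\R^d$, with attractor $K=\bigcup_if_i(K)$. It satisfies the \texttt{strong open set condition} (SOSC) if some bounded open set $O$ meets $K$ and has pairwise disjoint images $f_i(O)\subset O$. The study of $\dim_HK$ has followed two lines.

The first began with Falconer \cite{Fal}, who showed that the affinity dimension $\dim_{\rm aff}\cI$ bounds the box dimension from above, and equals $\dim_HK$ for typical translations when the contractions are strong enough. Under the SOSC and irreducibility assumptions, equality was proved by B\'ar\'any, Hochman and Rapaport \cite{BHR} for $d=2$ and by Rapaport \cite{Rap} for $d=3$. In 2026, Li, Pan and Zhang \cite{LPZ} proved it in every dimension for Zariski dense linear parts. Their projection theorem also covers certain reducible systems which satisfy a transversality condition.

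The second line concerns carpets, where several maps agree on a quotient space and the dimension is usually smaller. The planar theory is due to Bedford \cite{Bed}, McMullen \cite{McM}, Lalley and Gatzouras \cite{LG} and Bara\'nski \cite{Bar}; see \cite{KS} for dominated planar carpets with shears. Das and Simmons \cite{DS} treated diagonal sponges in $\R^d$. They found that for $d\ge3$ there can be a \texttt{dimension gap}: invariant measures do not suffice, and the weights of the maps must vary with time. Barral and Brunet \cite{BB} extended this to random diagonal sponges.

Between these lines lie the systems which are reducible but not diagonal. Fractal interpolation surfaces are natural examples, because they preserve the vertical direction. B\'ar\'any and Verma \cite{BV} found the Hausdorff dimension of the wedding cake surfaces of Massopust \cite{Mas} for typical or restricted parameters. They used a criterion which needs the Furstenberg measure to have large dimension. Ma{\l}ysz \cite{Mal} has since treated every common scaling factor. To our knowledge, no general formula was available for systems which combine shears or irreducible blocks with a carpet structure, even for triangular matrices in $\R^3$. We give such a formula here.

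\subsection{Block triangular systems}
Let $(\cA,\preceq)$ be a finite partially ordered set, and let $\R^d=\bigoplus_{\alpha\in\cA}X_\alpha$ be an orthogonal decomposition with $d_\alpha=\dim X_\alpha$. A matrix is \texttt{admissible} if it maps each $X_\alpha$ into $\bigoplus_{\beta\succeq\alpha}X_\beta$. We assume that the $M_i$ are admissible and that their diagonal blocks $A_i^\alpha\in GL(X_\alpha)$ have norm less than $1$. The block $\alpha$ is \texttt{conformal} if all $A_i^\alpha$ are similarities, which is always so when $d_\alpha=1$. Let $\Sigma_N=\mathcal S^N$, and write $f_w$, $M_w$, $A_w^\alpha$ for compositions along a word $w$.

\begin{definition}
The IFS $\cI$ is \texttt{full} if the following hold.
\begin{itemize}
\item[(F1)] The Zariski closure $G$ of the group generated by the $M_i$ contains every admissible matrix whose diagonal blocks are the identity for conformal $\alpha$ and have determinant $1$ for the other $\alpha$.
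\item[(F2)] For some word $w$, two eigenvalues of $M_w$ have equal modulus only if they belong to the same conformal block.
\end{itemize}
\end{definition}

Thus the shears allowed by $\preceq$ must really occur. Condition (F1) holds, for instance, if the $M_i$ generate a Zariski dense subgroup of the group of invertible admissible matrices.

Call $Q\subset\cA$ a \texttt{lower set} if $\alpha\preceq\beta\in Q$ implies $\alpha\in Q$. Then the $Q$-coordinates of $f_i(x)$ depend only on the $Q$-coordinates of $x$. This defines \texttt{factor maps} $f_i^Q$ on $X_Q=\bigoplus_{\alpha\in Q}X_\alpha$. They may coincide for different $i$, as they do in a column of a carpet.

\begin{definition}
The IFS $\cI$ is \texttt{separated} if, for every non-empty lower set $Q$, the distinct maps among the $f_i^Q$ satisfy the SOSC.
\end{definition}

For a probability vector $p$ on $\Sigma_N$, let $Nh_Q(p)$ be the Shannon entropy of the random map $f_w^Q$, where $w$ has law $p$. Put $h_\emptyset=0$. With $\sigma_1\ge\sigma_2\ge\cdots$ denoting singular values, set
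\[
\chi_{\alpha,i}(p)=-\frac1N\sum_wp_w\log\sigma_i(A_w^\alpha),\qquad
c(v,\chi)=\sum_{\alpha\in\cA}\sum_{i=1}^{d_\alpha}(v_\alpha-\chi_{\alpha,i})^+\quad(v\in\R^\cA),
\]
\[
\cB=\{b\in[0,\infty)^\cA:\ b_\alpha\ge b_\beta\text{ whenever }\alpha\preceq\beta\}.
\]
For $b\in\cB$, the set $\supp b=\{\alpha:b_\alpha>0\}$ is a lower set. A \texttt{schedule} of level $N$ is a family $\mathbf p=(p_t)_{t>0}$ of probability vectors on $\Sigma_N$ which, for some $\lambda>1$, is constant on each interval $[\lambda^k,\lambda^{k+1})$. Define
\begin{equation}\label{eq:cost}
\cE(\mathbf p,R)=\inf_b\int_0^\infty\Big(h_{\supp b(t)}(p_t)+c\big(-\dot b(t),\chi(p_t)\big)\Big)\,dt .
\end{equation}
The infimum is over the non-increasing Lipschitz paths $b\colon[0,\infty)\to\cB$ which start at $(R,\dots,R)$ and reach $0$. Finally, taking the supremum over schedules of level $N$, let
\[
D_N=\sup_{\mathbf p}\ \liminf_{R\to\infty}\frac{\cE(\mathbf p,R)}R .
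\]

\begin{theorem}\label{thm:main}
If $\cI$ is full and separated, then
\[
\dim_HK=\lim_{N\to\infty}D_N=\inf_ND_N .
\]
If moreover all blocks are conformal, in particular if all blocks are lines, then $\dim_HK=D_1$.
\end{theorem}

A path $b$ is a strategy for covering at scale $e^{-R}$. After reading $t$ symbols, we locate the remaining point in $X_\alpha$ up to an error $e^{-b_\alpha(t)}$. The first term in \eqref{eq:cost} counts the symbols which are still visible, and the second measures volume. The shears enter only through the constraint $b(t)\in\cB$. So the dimension is determined by the diagonal blocks, the order $\preceq$ and the coincidences among the factor maps.

With one block, Theorem~\ref{thm:main} gives a new proof of the result of \cite{LPZ} for sets. With lines as blocks and the trivial order, it gives a formula of the type found in \cite{DS}. It does not cover overlapping factors, or groups which are too small for (F1). Some hypothesis on the factors is necessary, as the Pisot examples of Przytycki and Urba\'nski \cite{PU} show.

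\subsection{Two explicit cases}
By \cite{DS}, non-constant schedules can be needed as soon as there are three blocks. They are not needed for two blocks joined by shears. For $0\le u\le d_\alpha$, put
\[
L_u^\alpha(p)=\sum_{i\le\lfloor u\rfloor}\chi_{\alpha,i}(p)+(u-\lfloor u\rfloor)\chi_{\alpha,\lfloor u\rfloor+1}(p).
\]

\begin{theorem}\label{thm:two}
Let $\cI$ be full and separated, with $\cA=\{1,2\}$ and $1\prec2$. Then
\[
\dim_HK=\lim_{N\to\infty}\max\big\{u+v:\ L_u^1(p)\le h_{\{1\}}(p),\ \ L_u^1(p)+L_v^2(p)\le h_{\{1,2\}}(p)\big\},
\]
where $u\in[0,d_1]$, $v\in[0,d_2]$ and $p$ is a probability vector on $\Sigma_N$. Moreover, $\dim_HK$ is the supremum of the dimensions of the self-affine measures of the iterates of $\cI$.
\end{theorem}

The next result replaces irreducibility in Falconer's formula by separation in the smallest factors.

\begin{theorem}\label{thm:aff}
Let $\cI$ be full. Suppose that for every minimal $\alpha\in\cA$ the maps $f_i^{\{\alpha\}}$, $i\in\mathcal S$, are distinct and satisfy the SOSC. Then
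\[
\dim_HK=\dim_BK=\min\{d,\dim_{\rm aff}\cI\}.
\]
\end{theorem}

\subsection{Fractal interpolation surfaces}
Let $U_i$ be affine contractions which map a triangle onto the cells of a triangulation of it. A fractal interpolation surface is the attractor $K$ of maps
\[
W_i(x,z)=(U_i(x),\,s_iz+\langle a_i,x\rangle+c_i),\qquad 0<|s_i|<1,
\]
where $a_i$ and $c_i$ are determined by the data.

\begin{corollary}\label{cor:fis}
We have $\dim_HK=\dim_BK=\dim_{\rm aff}\{W_i\}$ in each of the following cases.
\begin{itemize}
\item[(a)] The linear parts of the $U_i$ are strongly irreducible and proximal, and the linear parts of the $W_i$ have no common invariant plane.
\item[(b)] The set $K$ is a wedding cake surface of order $N\ge3$ as in \cite[Section 1.2]{BV}, the data are not all zero, and the $s_i\in(1/N,1)$ are arbitrary. The dimension is then $1+\log(\sum_is_i)/\log N$.
\end{itemize}
\end{corollary}

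The heart of the paper is Proposition~\ref{prop:box}, a multislicing estimate in the sense of B\'enard and He \cite{BH}. It has to hold for arbitrary measures, because the measures defined by schedules are not stationary and the Ledrappier--Young formula does not apply to them. Marstrand-type theorems for arbitrary sets and fractal measures on directions were recently proved by Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}. The idea of comparing nearby projections in order to exploit mass in the fibres comes from Wu \cite{Wu} and from \cite{LPTX,LPZ}. Lemma~\ref{lem:flat} plays the role that Hochman's inverse theorem \cite{Hoc} has in \cite{BHR}. None of these results is used in the proofs.

\section{Preliminaries}

\subsection{Notation}
Rescaling the spaces $X_\alpha$ changes neither the diagonal blocks nor the hypotheses. We may thus assume that $\|M_i\|<1$ and $\operatorname{diam}K\le1$. All $\chi_{\alpha,i}(p)$ lie between
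\[
\chi_-=-\log\max_i\|M_i\|>0\quad\text{and}\quad\chi_+=\log\max_i\|M_i^{-1}\|.
\]
Let $\Pi\colon\mathcal S^{\mathbb N}\to K$ be the natural projection and $\sigma$ the shift. For $b\in\R^\cA$, write
\[
B(b)=\{x:\ |x_\alpha|\le e^{-b_\alpha}\text{ for all }\alpha\}.
\]

The function $c$ is convex, positively homogeneous and Lipschitz, and it is non-decreasing in $v$. Replacing $b_\alpha(t)$ by $\min\{b_\alpha(t),(R'-\chi_-t)^+\}$, where $R'\le R$, does not increase the integral in \eqref{eq:cost}. Hence $\cE$ is non-decreasing in $R$, and it suffices to use paths which vanish for $t\ge R/\chi_-$. A very fast descent shows that $\cE(\mathbf p,R)\le dR$.

\subsection{Separation}
Let $\cI$ be separated, with open sets $O_Q$, and let $K^Q$ be the projection of $K$ to $X_Q$. For each $Q$, some word maps $K^Q$ into $O_Q$, and so does every word which contains it. Concatenating these words gives a word $w_0$ with
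\begin{equation}\label{eq:marker}
f_{w_0}^Q(K^Q)\subset O_Q\quad\text{for all }Q.
\end{equation}
Since $K^Q\subset\overline{O_Q}$, two words $w,w'$ of equal length with different sequences of factor maps satisfy
\begin{equation}\label{eq:disjoint}
f_w^Q(O_Q)\cap f_{w'}^Q(K^Q)=\emptyset .
\end{equation}
In particular, for words of a given length, $f_w^Q$ determines the factor map of each symbol of $w$.

\subsection{Lyapunov exponents}
Let $\cI$ be full and separated. For a probability vector $q$ on $\Sigma_N$, the Lyapunov exponents per symbol are $\bar\chi(q)=\lim_r\chi(q^{\times r})$. The exponents of a conformal block coincide. We therefore index exponents by a set $\cJ$ with one element for each conformal block and $d_\alpha$ elements for each other block. The block of $k\in\cJ$ is denoted by $[k]$. We call $q$ \texttt{simple} if it has full support and the $\bar\chi_k(q)$, $k\in\cJ$, are distinct.

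The words of length $N$ generate a subgroup of index $N$ in the free group on $\mathcal S$. The group described in (F1) is connected. Hence (F1) also holds for $\{M_w\}_{w\in\Sigma_N}$.

\begin{lemma}\label{lem:approx}
Let $\eps>0$ and let $N$ be large. There are $N'\ge N$ and a finite set of simple vectors on $\Sigma_{N'}$ with the following property. For every $p$ on $\Sigma_N$, one of these vectors $q$ satisfies $h_Q(q)\ge h_Q(p)-\eps$ for all $Q$ and $|\bar\chi_k(q)-\chi_k(p)|\le\eps$ for all $k$.
\end{lemma}

\begin{proof}
Let $w^*\in\Sigma_N$ be an initial part of the periodic repetition of the word in (F2). For large $N$, the numbers $\chi_k(\delta_{w^*})$ are separated by a constant. Fix $\eta\ll\eps$. Since $\chi$ is affine, there is $t\in[\eta,2\eta]$ for which the numbers $\chi_k((1-t)p+t\delta_{w^*})$ are separated by some $\eta'>0$ independent of $p$ and $N$. Approximate this vector closely by a vector $p'$ from a finite set of fully supported vectors. Let $q$ be the law of $wv$, where $w$ has law $p'$ and $v$ is independent and uniform on $\Sigma_\ell$. If $N\gg\ell$, the entropy bound follows from concavity and \eqref{eq:disjoint}. It remains to make $|\bar\chi(q)-\chi(p')|$ much smaller than $\eta'$.

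Let $\alpha$ be non-conformal and $i<d_\alpha$. By (F1) and \cite{GM}, the action on $\wedge^iX_\alpha$ is strongly irreducible and proximal. So the direction of $\wedge^iA_v^\alpha x$ converges in law as $\ell\to\infty$, uniformly in $x\neq0$, to a measure which vanishes on hyperplanes \cite[Part A, Chapter III]{BL}. Given $\delta>0$, we can thus choose $\ell$ and $c_0>0$ with
\[
\PP\big(|\langle\wedge^iA_v^\alpha x,y\rangle|\ge c_0\big)\ge1-\delta\quad\text{for all unit vectors }x,y.
\]
Take for $y$ the most expanded direction of $\wedge^iA_w^\alpha$. Then, for every unit vector $x$,
\[
\E\log\|\wedge^iA_w^\alpha\|\ \ge\ \E\log|\wedge^iA_{wv}^\alpha x|\ \ge\ \E\log\|\wedge^iA_w^\alpha\|+\log c_0-O(\delta(N+\ell)).
\]
By iteration, the same bounds hold for the growth rate of independent products on $\wedge^iX_\alpha$. Determinants and similarity ratios are multiplicative. Taking $\delta$ small and then $N$ large completes the proof.
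\end{proof}

\subsection{The local lemma}
We use the Lov\'asz local lemma in the following form \cite[Theorem 1.1]{HSS}.

\begin{lemma}\label{lem:lll}
Consider independent random variables and finitely many events $G_l$, each determined by some of the variables. Suppose that each $G_l$ shares variables with at most $r$ others and that $\PP(G_l)\ge1-2^{-r-1}$. Then $\PP(\bigcap G_l)>0$. If an event $H$ shares variables with at most $k$ of the $G_l$, then $\PP(H\mid\bigcap G_l)\le2^k\PP(H)$.
\end{lemma}

\section{The mass of a random box}

In this section $\cI$ is full and $q$ is a fixed simple vector on $\Sigma_N$. Let $(g_\tau)_{\tau\in\mathbb Z}$ be independent copies of $M_w$, where $w$ has law $q$. For $\tau\ge0$, write $g^\tau=g_\tau\cdots g_1$ and $g^{-\tau}=(g_0\cdots g_{1-\tau})^{-1}$. Let $\cF_\tau$ be generated by $(g_s)_{s\le\tau}$. The exponents per matrix are $\chi=N\bar\chi(q)$.

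\begin{proposition}\label{prop:box}
Let $L\ge1$ and $\eps>0$, and let $n$ be large in terms of $L$, $\eps$ and $q$. Let $\nu$ be any Borel probability measure on a set of diameter at most $1$, and let $x$ have law $\nu$ and be independent of the matrices. Let $b\in\cB$ with all $b_\alpha\le Ln$. Then, with probability at least $1-\eps$, there is $b'\in\cB$ such that $b'_\alpha\le(b_\alpha-n\min_k\chi_k)^+$ for all $\alpha$ and
\begin{equation}\label{eq:box}
\nu\{y:\ g^n(y-x)\in B(b)\}\le\nu(x+B(b'))\,e^{-c(b-b',\,n\chi)+\eps n}.
\end{equation}
\end{proposition}

The proof follows the difference $g^\tau(y-x)$. At most times, its size in each block is governed by a single Oseledets coordinate. After rescaling, $x$ and $y$ then lie on two parallel sheets. Lemma~\ref{lem:flat} shows that the second sheet can keep comparable mass near $x$ only if the measure on the first sheet is as spread out as possible. A fractional moment combines these gains over time.

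\subsection{Oseledets coordinates}
Oseledets' theorem gives an equivariant splitting $\R^d=\bigoplus_{k\in\cJ}E_k(\tau)$, where $E_k$ is contracted at rate $\chi_k$. The sum of the spaces with exponent below a given number is $\cF_\tau$-measurable, and the sum of the remaining spaces depends only on $(g_s)_{s>\tau}$. The same holds for the other cocycles below. The exponents are distinct, so comparing them on an invariant subspace gives
\begin{equation}\label{eq:adapted}
\bigoplus_{[k]\succeq\alpha}E_k(\tau)=\bigoplus_{\beta\succeq\alpha}X_\beta .
\end{equation}

Consider the diagonal cocycle on $X_{[k]}$. Let $F_k(\tau)$ be the sum of its Oseledets spaces with exponent at most $\chi_k$, modulo the sum of those with exponent less than $\chi_k$, with the quotient norm. This space is $\cF_\tau$-measurable. It is a line or a conformal block, so $g^\tau\colon F_k(0)\to F_k(\tau)$ is a similarity. Its ratio is $\varrho_k(\tau)=e^{-\tau\chi_k+o(|\tau|)}$.

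Define $\pi_k\colon\R^d\to F_k(\tau)$ by taking the $E_k(\tau)$-component, then its $X_{[k]}$-coordinate, and then the class of that coordinate. The map $\pi_k$ commutes with the cocycle and restricts to an isomorphism on $E_k(\tau)$. We call $\tau$ a \texttt{$Z$-regular} time if the inverses of these isomorphisms have norm at most $Z$.

\subsection{Configurations}
Given a linear ordering of $\cJ$, let $j(\alpha)$ be the largest $k$ with $[k]\preceq\alpha$. We call such a map $j\colon\cA\to\cJ$ a \texttt{configuration}, and its level sets $C$ \texttt{classes}. The class $C$ has least element $[j(C)]$, and contains everything that lies between two of its elements. Hence deleting the entries which join different classes is a homomorphism $g\mapsto\bar g$ on admissible matrices. By \eqref{eq:adapted}, the Oseledets space $\bar E_k$ of $\bar g^\tau$ is the projection of $E_k$ to $X_C=\bigoplus_{\alpha\in C}X_\alpha$, where $[k]\in C$. Put
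\[
U=\bigoplus_{\chi_k<\chi_{j([k])}}\bar E_k,\qquad
V=\bigoplus_{\chi_k\ge\chi_{j([k])}}\bar E_k,\qquad
U^+=U\oplus\bigoplus_C\bar E_{j(C)} .
\]
When the time is omitted, it is $0$. The spaces $U(\tau)$ and $U^+(\tau)$ are $\cF_\tau$-measurable, and $V(\tau)$ is independent of $\cF_\tau$. The coordinates in the blocks $[j(C)]$ identify $U^+/U$ with $\bigoplus_CF_{j(C)}$. A vector in $U^+$ is \texttt{normalised} if its image in every $F_{j(C)}$ has length $1$.

Let $\hat g^\tau$ be equal to $\bar g^\tau/\varrho_{j(C)}(\tau)$ on $X_C$. This cocycle preserves normalised vectors. It expands $U$ exponentially, and it expands volume in $U$ at the rate
\[
c_j=c\big((\chi_{j(\alpha)})_{\alpha\in\cA},\chi\big).
\]
Let $\Theta\colon U^+\to U$ be the projection along $V$. Given $\cF_0$, it takes values in a translate of
\[
\mathcal T=\bigoplus_C\operatorname{Hom}(F_{j(C)},U\cap X_C).
\]

\begin{lemma}\label{lem:span}
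Almost surely, the conditional law of $\Theta$ given $\cF_0$ is not carried by a proper affine subspace of this translate.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the smallest Zariski closed subset of the Grassmannian which contains $V$ almost surely. We have $V(0)=\bar g_1^{-1}V(1)$, and $V(1)$ is independent of $g_1$. So $\mathcal V$ is invariant under all values of $\bar g_1$, and hence under $\bar g$ for all $g$ in the group in (F1). Now fix the past. An affine relation which holds almost surely for $\Theta$ holds for the projection along any element of $\mathcal V$ complementary to $U$.

Let $t\in\mathcal T$, regarded as a map $U^+\to U$ which vanishes on $U$. On the class $C$, it depends only on the coordinate in $X_{[j(C)]}$. Extend it linearly to all values of that coordinate. This gives an admissible matrix $T=\bar T$ which has image in $U$ and vanishes on $U$. Its diagonal blocks are nilpotent. They vanish on conformal blocks, because $U$ has no component in $X_{[j(C)]}$ if that block is conformal. Thus $1+T$ belongs to the group in (F1). The space $(1+T)V\in\mathcal V$ is complementary to $U$, and the projection along it is $\Theta-t$. So the relation holds on all of $\Theta+\mathcal T$.
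\end{proof}

\subsection{Two parallel sheets}

\begin{lemma}\label{lem:flat}
Fix a configuration $j$, and numbers $A\ge1$ and $\eps>0$. Let $u\in U^+$ be normalised and let $\nu_1,\nu_2$ be probability measures on $U$, all $\cF_0$-measurable. Let $\nu'\le\nu_1$ be an $\cF_m$-measurable measure such that:
\begin{itemize}
\item[(a)] $\nu'$ is the first marginal of a measure on $\{(z,z'):|\hat g^m(z'+u-z)|\le A\}$ whose second marginal is at most $A\nu_2$;
\item[(b)] $\nu_1\{z':|\hat g^m(z'-z)|\le A\}\ge e^{-m(c_j-\eps)}$ for $\nu'$-almost every $z$.
\end{itemize}
Then $\E\,\nu'(U)\to0$ as $m\to\infty$, uniformly in $u,\nu_1,\nu_2,\nu'$.
\end{lemma}

\begin{proof}
If $U=0$, then $c_j=0$ and (b) forces $\nu'=0$. Assume $U\ne0$. We allow the data to depend on $m$.

\emph{Step 1: adapted norms.} Let $\xi>0$ be smaller than all gaps between the exponents. For $z\in U$, put
\[
\|z\|_\tau^2=\sum_{s\le\tau}e^{2\xi(\tau-s)}|\hat g^sz|^2 .
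\]
This is a finite, $\cF_\tau$-measurable Euclidean norm, and for a constant $C_0$,
\begin{equation}\label{eq:norms}
e^\xi\|z\|_\tau\le\|z\|_{\tau+1}\le C_0\|z\|_\tau .
\end{equation}
Its unit ball has volume at most $e^{-\tau c_j+o(\tau)}$. The law of $\sup_z\|z\|_\tau/|\hat g^\tau z|$ does not depend on $\tau$.

Let $\gamma_\tau$ be the Gaussian density on $U$ proportional to $e^{-\|z\|_\tau^2/2}$. For $s<\tau$, we have $\gamma_s=\gamma_\tau*\gamma_{s,\tau}$ with $\gamma_{s,\tau}$ Gaussian. Set $\theta=\Theta u$ and
\[
\varphi_\tau=\nu_1*\gamma_\tau,\qquad \zeta_\tau^\theta=\nu_2*\delta_\theta*\gamma_\tau .
\]
Fix $\eps'\in(0,1)$ with $\eps'c_j\le\eps/2$. Let $m'=\lfloor(1-\eps')m\rfloor$ and $\ell=\lfloor\sqrt m\rfloor$, and choose $\tau$ uniformly from $(\ell,m']$. Expectations now include this choice. We write $F\approx F'$ if $\E\|F-F'\|_{L^1(U)}\to0$.

\emph{Step 2: the ratio of the two densities varies slowly.} For $\psi\colon U\to[0,1]$, let
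\[
\mathcal R_\tau^\theta(\psi)=\int\big((1-\psi)^2\varphi_\tau+\psi^2\zeta_\tau^\theta\big).
\]
Its minimum $r_\tau^\theta\in[0,1]$ is attained at $\psi_\tau=\varphi_\tau/(\varphi_\tau+\zeta_\tau^\theta)$. Completing the square and applying Cauchy--Schwarz gives
\begin{equation}\label{eq:risk}
\|(1-\psi)\varphi_\tau-\psi\zeta_\tau^\theta\|_1^2\le2\big(\mathcal R_\tau^\theta(\psi)-r_\tau^\theta\big).
\end{equation}
Take $\psi=\psi_{\tau-\ell}*\gamma_{\tau-\ell,\tau}$. By \eqref{eq:norms}, it is $O(e^{-\xi\ell})$-Lipschitz for $\|\cdot\|_\tau$. Jensen's inequality gives $\mathcal R_\tau^\theta(\psi)\le r_{\tau-\ell}^\theta$. The sum of $r_{\tau-\ell}^\theta-r_\tau^\theta$ over $\tau$ telescopes to at most $\ell$. So the right side of \eqref{eq:risk} tends to $0$ in mean, and
\begin{equation}\label{eq:phi}
\phi:=(1-\psi)\varphi_\tau\approx\psi\zeta_\tau^\theta .
\end{equation}

\emph{Step 3: $\phi$ is almost translation invariant.} Fix an integer $r\ge0$. Resample the matrices $g_s$ with $s>\tau+r$, let $\theta'$ be the new value of $\theta$, and put $v=\theta'-\theta$. By stationarity, $\|v\|_\tau$ is bounded in probability. The Lipschitz bound therefore gives $\E|\mathcal R_\tau^{\theta'}(\psi)-\mathcal R_\tau^\theta(\psi)|\to0$, with the same function $\psi$. Also $\E r_\tau^{\theta'}=\E r_\tau^\theta$, since $\theta$ and $\theta'$ have the same law given $\cF_\tau$. Applying \eqref{eq:risk} to $\theta'$, we get
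\begin{equation}\label{eq:shift}
\phi\approx\psi\zeta_\tau^{\theta'}\approx(\psi\zeta_\tau^\theta)(\cdot-v)\approx\phi(\cdot-v).
\end{equation}

Repeat the resampling independently to obtain $v_1,v_2,\dots$. By Lemma~\ref{lem:span} at time $\tau+r$, the corresponding differences of projections span $\mathcal T$ almost surely. Evaluation at a normalised vector maps $\mathcal T$ onto $U$, uniformly in that vector. So, by stationarity, for each $\eta>0$ there is $A_1$, independent of $m$, $r$ and $u$, such that the following holds with probability at least $1-\eta$. We have $\|v_i\|_{\tau+r}\le A_1$ for $i\le A_1$, and every vector in the unit ball of $\|\cdot\|_{\tau+r}$ is a combination of these $v_i$ with coefficients at most $A_1$ in modulus.

On this event we round the coefficients. Every $w$ with $\|w\|_\tau\le1$ is then an integer combination of the $v_i$, with coefficients bounded in terms of $A_1$ and $r$, plus an error of $\|\cdot\|_\tau$-norm at most $A_1^2e^{-\xi r}$. The integer combination is controlled by \eqref{eq:shift}. The error is controlled by the bound $\|\phi(\cdot+w)-\phi\|_1=O(\|w\|_\tau)$. Let $m\to\infty$, then $r\to\infty$, then $\eta\to0$. This gives
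\begin{equation}\label{eq:inv}
\E\sup_{\|w\|_\tau\le1}\|\phi(\cdot+w)-\phi\|_1\to0 .
\end{equation}

\emph{Step 4: conclusion.} Given the matrices, let $z$ have law $\nu_1$. Let $Y_{m'}-z$ have law $\gamma_{m'}$ and put $Y_{s-1}=Y_s+\Xi_s$, where $\Xi_s$ has law $\gamma_{s-1,s}$. All these increments are independent. Then $Y_s$ has density $\varphi_s$, and $\|\Xi_s\|_s$ has uniformly Gaussian tails. Put $\rho_s=\varphi_{s-1}(Y_{s-1})/\varphi_s(Y_s)$. Using $\varphi_{\tau-1}=\varphi_\tau*\gamma_{\tau-1,\tau}$, we have
\[
\E\big[(1-\psi(Y_\tau))|\rho_\tau-1|\big]\le\E\iint(1-\psi(y))\,|\varphi_\tau(y+w)-\varphi_\tau(y)|\,\gamma_{\tau-1,\tau}^{*2}(w)\,dy\,dw .
\]
This tends to $0$ by \eqref{eq:inv} and the Lipschitz bound for $\psi$.

Write $\E'$ for the integral in which $\nu'$ replaces $\nu_1$ as the distribution of $z$. Then $Y_\tau$ has density $\varphi'=\nu'*\gamma_\tau\le\varphi_\tau$. The vector $u-\theta$ is normalised and lies in $\bigoplus_C\bar E_{j(C)}$, so $\hat g^m(u-\theta)$ is bounded in probability. Hence the supremum of $\|z'+\theta-z\|_m$ over the pairs in (a) is bounded in probability. By \eqref{eq:norms}, the same supremum for $\|\cdot\|_\tau$ tends to $0$ in probability. Thus $(\varphi'-A\zeta_\tau^\theta)^+\approx0$. Since
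\[
\min\{\varphi_\tau,A\zeta_\tau^\theta\}\le A\big((1-\psi)\varphi_\tau+\psi\zeta_\tau^\theta\big),
\]
it follows from \eqref{eq:phi} that $(\varphi'-2A\phi)^+\approx0$. Therefore $\E'\min\{1,|\rho_\tau-1|\}\to0$.

By \eqref{eq:norms}, $\|y+w\|_{s-1}^2\le\|y\|_s^2+O(\|w\|_s^2)$. Comparing the Gaussian kernels gives $\log^+(1/\rho_s)=O(1+\|\Xi_s\|_s^2)$, so these variables are uniformly integrable. Hence $\E'\sum_{s=1}^{m'}\log^+(1/\rho_s)=o(m)$. Since $\sup\varphi_0$ is bounded in probability, the event
\[
\varphi_{m'}(Y_{m'})\ge e^{\eps m/3}
\]
has $\E'$-mass tending to $0$. Its complement also has $\E'$-mass tending to $0$. Indeed, with probability tending to $1$, the set in (b) lies within $\|\cdot\|_{m'}$-distance $1$ of $z$, and
\[
\varphi_{m'}(Y_{m'})\ge e^{m'c_j-o(m)}e^{-m(c_j-\eps)}\ge e^{\eps m/2-o(m)} .
\]
So the total mass $\E\,\nu'(U)$ tends to $0$.
\end{proof}

Let $\eps_m$ be the essential supremum of $\E[\nu'(U)\mid\cF_0]$ over all configurations and all data allowed in Lemma~\ref{lem:flat}. There are finitely many configurations, and for each of them the data can be patched along $\cF_0$-measurable events. The lemma therefore gives $\E\,\eps_m\to0$. We write $\eps_m(\tau)$ for this variable shifted to time $\tau$.

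\subsection{Proof of Proposition~\ref{prop:box}}
We prove the statement with $O(\eps)$ in the exponent and with probability tending to $1$, uniformly in $\nu$ and $b$.

\emph{Step 1: reductions.} It suffices to find an order-reversing $b'\in\R^\cA$ which satisfies \eqref{eq:box}. Indeed, replacing $b'_\alpha$ by $\min\{b'_\alpha,b_\alpha-n\min_k\chi_k\}$, and then by its positive part, does not decrease the right side.

Add to $x$ an independent vector which is uniform in the ball of radius $e^{-2Ln}$. The inequality for the smoothed measure, with $b-1$ in place of $b$ and some $b'\le b$, implies the one for $\nu$ with $b$ and $b'-1$, up to a constant factor. So we may assume that $\nu$ is smoothed in this way, if we allow diameter $2$ and $b_\alpha\ge-1$.

Let $S=\{y:g^n(y-x)\in B(b)\}$. If $\nu(S)\le e^{-dLn}$, we take $b'=(-1,\dots,-1)$. Assume the contrary. By smoothness, with probability tending to $1$, the slabs $\{y:|\pi_k(y-x)|<e^{-(d+3)Ln}\}$ have total measure at most $e^{-dLn}/2$. Thus half of the mass of $S$ lies on points $y$ with
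\[
e^{-(d+3)Ln}\le|\pi_k(y-x)|\le n\quad\text{for all }k.
\]
There is an $\cF_0$-measurable family of $n^{O(1)}$ \texttt{labels} $u=(u_k)\in\prod_kF_k(0)$, with all $u_k\ne0$, such that each such $y$ satisfies
\begin{equation}\label{eq:label}
|\pi_k(y-x)-u_k|\le|u_k|/n\quad\text{for all }k
\end{equation}
for some label. Let $S_u$ be the set of $y\in S$ which satisfy \eqref{eq:label}. Some label then has
\begin{equation}\label{eq:popular}
\nu(S_u)\ge n^{-O(1)}\nu(S).
\end{equation}
For each label, define an order-reversing vector $\beta(t)$ by
\[
\beta_\alpha(t)=\min_{[k]\preceq\alpha}\big(t\chi_k-\log|u_k|\big).
\]
We will take $b'=\beta(0)$ for a label which satisfies \eqref{eq:popular}.

\emph{Step 2: constants.} Choose $Z$ such that a time is $Z$-regular with probability at least $1-\eps$, and put $Z'=2d^2Z$. Let $C_1=C_1(Z,d)\ge1$ be large enough for the overlap bounds in Step 3. Choose $\Gamma$, and then $\delta$, with
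\[
4C_1\le e^{\Gamma\eps},\qquad 2\sqrt\delta\le e^{-\Gamma\max_jc_j}.
\]
Put $A=\max\{C_1/\delta,\,Z'+d+1\}$. Choose $m\ge2\Gamma$ with $\PP(\eps_m\le\delta)\ge1-\eps$, and set $\kappa=\Gamma/m\le1/2$. These numbers stay fixed as $n\to\infty$.

\emph{Step 3: tests.} A \texttt{test} consists of a partition of $\R^d$ into cells $D$ and a set $Y$, called its window. Put $D^*=D+Y$. The overlap of the test is the largest number of sets $D^*$ which contain one point.

Fix a label $u$ and a set $J$ of multiples of $m$ in $[0,n-m]$. Call $\tau\in J$ \texttt{active} if $\eps_m(\tau)\le\delta$ and any two of the numbers $|g^\tau u_k|$ differ by a factor of at least $n$. This event belongs to $\cF_\tau$. Ordering $\cJ$ by these numbers defines a configuration $j=j_\tau$. Let $P_\tau$ be $g^\tau$ followed by division of each coordinate $x_\alpha$ by $\max_{[k]\preceq\alpha}|g^\tau u_k|$.

At an active time, an entry of $g_{\tau+m}\cdots g_{\tau+1}$ which joins different classes is reduced by a factor $O_m(1/n)$ in these coordinates. Hence
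\begin{equation}\label{eq:decouple}
P_{\tau+m}=\big(\hat g^{\tau+m}(\hat g^\tau)^{-1}+O_m(1/n)\big)P_\tau .
\end{equation}
Let $\bar u\in U^+(\tau)$ be the normalised vector orthogonal to $U(\tau)$ whose images in the $F_{j(C)}(\tau)$ are $g^\tau u_{j(C)}/|g^\tau u_{j(C)}|$.

We perform the following tests in chronological order.
\begin{itemize}
\item[(T0)] At time $0$, the window is $nB(\beta(0))$. The cells form a grid of boxes comparable to $B(\beta(0))$, with $D-D\subset B(\beta(0))$.
\item[(T1)] At each active time $\tau$, the cells are the $P_\tau$-preimages of the products of a unit cube in $U(\tau)$ and a cube of side $n^{-1/2}$ in $U(\tau)^\perp$. The window is
\[
P_\tau^{-1}\{v:\ |v|\le Z',\ \operatorname{dist}(v,\bar u+U(\tau))\le n^{-1/2}\}.
\]
\item[(T2)] Each test (T1) is followed at time $\tau+m$ by a test whose cells are the $P_{\tau+m}$-preimages of unit cubes. The window is $P_{\tau+m}^{-1}\{|v|\le Z'\}$.
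\item[(T3)] At time $n$, the window is $Y=(g^n)^{-1}B(b)$. The cells form a grid of parallelotopes comparable to $Y$, with $D-D\subset Y$.
\end{itemize}
The overlap of (T0) is $n^{O(1)}$. The other overlaps are at most $C_1$.

After some tests have been performed, each choice of cells gives a pair $I=\bigcap D$, $I^*=\bigcap D^*$. Let $I_0$ be its cell from (T0). If $\nu(I)>0$, give the pair the weight
\[
\nu(I_0)^{-\kappa}\,\nu(I)^{1/2+\kappa}\,\nu(I^*)^{1/2}.
\]
By Cauchy--Schwarz, the total weight after (T0) is $n^{O(1)}$, and each later test multiplies it by at most $\sqrt{C_1}$.

\emph{Step 4: the gain in} (T2). Fix a pair $(I,I^*)$ of positive weight, just after (T1) at time $\tau$. For the cells $D$ of (T2), put
\[
p_D=\frac{\nu(I\cap D)}{\nu(I)},\qquad p_D^*=\frac{\nu(I^*\cap D^*)}{\nu(I^*)} .
\]
Then $\sum p_D=1$ and $\sum p_D^*\le C_1$. We claim that
\begin{equation}\label{eq:gain}
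\E\Big[\sum_Dp_D^{1/2+\kappa}(p_D^*)^{1/2}\ \Big|\ \cF_\tau\Big]\le2\sqrt{C_1}\,e^{-\Gamma(c_j-\eps)}.
\end{equation}
The cells with $p_D\le e^{-m(c_j-\eps)}$ contribute at most $\sqrt{C_1}e^{-\Gamma(c_j-\eps)}$. The cells with $p_D^*\le\delta p_D$ contribute at most $\sqrt\delta$. The family $\mathcal D$ of remaining cells contributes at most $(C_1\sum_{\mathcal D}p_D)^{1/2}$.

Choose $x_0\in I$, and let $z(y)$ be the orthogonal projection of $P_\tau(y-x_0)$ to $U(\tau)$. Up to an error $O(n^{-1/2})$, the vector $P_\tau(y-x_0)$ equals $z(y)$ for $y\in I$ and $z(y)+\bar u$ for $y\in I^*$. It is bounded on both sets. Let $\nu_1$ and $\nu_2$ be the images under $z$ of $\nu(\cdot\mid I)$ and $\nu(\cdot\mid I^*)$. Let $\nu'$ be the image of the restriction of $\nu(\cdot\mid I)$ to the cells in $\mathcal D$. Consider the image under $z\times z$ of
\[
\sum_{D\in\mathcal D}p_D\ \nu(\cdot\mid I\cap D)\times\nu(\cdot\mid I^*\cap D^*).
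\]
Its first marginal is $\nu'$, and its second is at most $(C_1/\delta)\nu_2$. For large $n$, \eqref{eq:decouple} shows that it satisfies condition (a) of Lemma~\ref{lem:flat}, at time $\tau$ and with the vector $\bar u$. Condition (b) follows from \eqref{eq:decouple} and the lower bound on $p_D$. Thus $\E[\sum_{\mathcal D}p_D\mid\cF_\tau]\le\eps_m(\tau)\le\delta$. The choice of $\delta$ now gives \eqref{eq:gain}.

\emph{Step 5: iteration.} Let $\mathcal W$ be the final total weight, and let $\Lambda=m\sum_{\tau\text{ active}}c_{j_\tau}$. Iterating \eqref{eq:gain} gives
\[
\E\big[\mathcal We^{\kappa\Lambda}\big]\le n^{O(1)}(2C_1e^{\Gamma\eps})^{n/m}.
\]
There are $n^{O(1)}$ labels and at most $2^{n/m}$ sets $J$. By the choice of $\Gamma$, the sum of all these expectations is at most $n^{O(1)}e^{2\kappa\eps n}$. Now let $(I,I^*)$ be the final pair with $x\in I$. By Markov's inequality, with probability tending to $1$,
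\begin{equation}\label{eq:markov}
\Big(\frac{\nu(I^*)}{\nu(I)}\Big)^{1/2}\Big(\frac{\nu(I)}{\nu(I_0)}\Big)^\kappa\le e^{-\kappa\Lambda+3\kappa\eps n}\quad\text{for all }u\text{ and }J.
\end{equation}

\emph{Step 6: the choice of $u$ and $J$.} Choose $u$ as in \eqref{eq:popular}. Let $J$ consist of those $\tau$ for which $\tau$ and $\tau+m$ are both $Z$-regular. We check that $y-x$ lies in every window when $y\in S_u$.

At a $Z$-regular time, the $E_k$-component of $g^\tau(y-x)$ has norm at most $2Z|g^\tau u_k|$. By \eqref{eq:adapted}, it contributes only to blocks $\alpha\succeq[k]$. Hence $|P_\tau(y-x)|\le Z'$, which settles (T2) and the first condition in (T1). If $\tau$ is active, the contributions to block $\alpha$ of $P_\tau(y-x)$ from $k\ne j(\alpha)$ are $O(Z/n)$. By \eqref{eq:label}, the remaining contributions add up to a vector within $O(Z/n)$ of $\bar u+U(\tau)$. This settles (T1). The same norm bound gives (T0) with probability tending to $1$, and (T3) is the definition of $S$.

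Thus $S_u\subset I^*$. Also $I\subset S$ by (T3), so $\nu(I^*)/\nu(I)\ge n^{-O(1)}$. At the cost of a polynomial factor, we may therefore lower the exponent $1/2$ in \eqref{eq:markov} to $\kappa$. Since $I_0\subset x+B(\beta(0))$, we obtain for large $n$
\begin{equation}\label{eq:almost}
\nu(S)\le\nu(x+B(\beta(0)))\,e^{-\Lambda+4\eps n}.
\end{equation}

It remains to estimate $\Lambda$. The $\chi_k$ are distinct, and $\log\varrho_k(\tau)=-\tau\chi_k+o(n)$ uniformly for $0\le\tau\le n$. So outside boundedly many intervals of length $o(n)$, the numbers $|g^\tau u_k|$ differ by factors of at least $n$, and $\dot\beta_\alpha=\chi_{j_\tau(\alpha)}$ on $[\tau,\tau+m]$. By the ergodic theorem, with probability tending to $1$, at most a fraction $4\eps$ of the steps fail the regularity conditions or have $\eps_m(\tau)>\delta$. By convexity,
\[
\Lambda\ge\int_0^nc(\dot\beta,\chi)\,dt-O(\eps n)\ge c(\beta(n)-\beta(0),n\chi)-O(\eps n).
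\]
Finally, take $y\in S_u$. By \eqref{eq:adapted}, $\pi_k$ depends only on the coordinates in blocks $\gamma\preceq[k]$. Its norm at time $n$ is bounded in probability. As $b$ is order-reversing, $|g^nu_k|\le e^{o(n)-b_\alpha}$ whenever $[k]\preceq\alpha$. Thus $\beta(n)\ge b-o(n)$, and \eqref{eq:almost} gives \eqref{eq:box} with $b'=\beta(0)$. \qed

\section{Hausdorff dimension of block triangular self-affine sets}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
For every $N$, we have $\dim_HK\le D_N$.
\end{proposition}

\begin{proof}
Let $s>D_N$ and $\lambda=1+\eps$. Put $t_0=0$ and $t_k=N\lfloor\lambda^k/N\rfloor$ for $k\ge1$, and let $n_k=t_{k+1}-t_k$. Given $\omega\in\mathcal S^{\mathbb N}$, cut its symbols in positions $(t_k,t_{k+1}]$ into words of length $N$. Let $p_k$ be their empirical distribution, chosen arbitrarily if $n_k=0$. These vectors define a schedule $\mathbf p$. So $\cE(\mathbf p,R)<sR$ for infinitely many integers $R$.

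Fix $R$, and let $k_1=O(\log R)$ be the least index with $t_{k_1}\ge R/\chi_-$. The condition $\cE(\mathbf p,R)<sR$ depends only on $(p_k)_{k<k_1}$, and there are $e^{o(R)}$ such sequences. It suffices to show that the points with one given such sequence can be covered by $e^{(s+O(\eps))R}$ balls of radius $e^{-R}$. Summing over large $R$ then gives $\dim_HK\le s+O(\eps)$.

Take a path $b$ of cost less than $sR$ which vanishes after time $R/\chi_-$. Put $b_k=b(t_k)$ and $Q_k=\supp b_k$. Let $T=\chi_+\max_{k<k_1}n_k=O(\eps R)$, and introduce margins by
\[
\tilde b_{k,\alpha}=b_{k,\alpha}-T\,\#\{\gamma:\gamma\prec\alpha\}.
\]
Let $\mathcal N_k$ be the number of translates of $B(\tilde b_k)$ needed to cover the points $\Pi(\sigma^{t_k}\omega)$, where $\omega$ has the given empirical distributions. Since $\operatorname{diam}K\le1$, only the coordinates in $Q_k$ matter, and $\mathcal N_{k_1}=1$.

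By the usual bound for type classes, the words $w$ in positions $(t_k,t_{k+1}]$ give at most $e^{n_kh_{Q_k}(p_k)}$ maps $f_w^{Q_k}$. Because of the margins, the off-diagonal entries of $M_w$ displace block $\alpha$ of $B(\tilde b_{k+1})$ by $O(e^{-T-\tilde b_{k+1,\alpha}})$. All singular values of $A_w^\alpha$ are at least $e^{-T}$. So $M_wB(\tilde b_{k+1})$ lies in a bounded multiple of the image of this box under the block diagonal part of $M_w$. The logarithm of its covering number by translates of $B(\tilde b_k)$ is therefore at most
\[
O(1)+\sum_\alpha\max_{0\le i\le d_\alpha}\Big(i(b_{k,\alpha}-b_{k+1,\alpha})+\log\|\wedge^iA_w^\alpha\|\Big).
\]
Submultiplicativity of the norms gives
\[
\log\mathcal N_k\le\log\mathcal N_{k+1}+n_kh_{Q_k}(p_k)+c\big(b_k-b_{k+1},n_k\chi(p_k)\big)+O(1).
\]
Sum over $k$, using the convexity of $c$ and the fact that $\supp b(t)$ changes at most $d$ times. We get $\log\mathcal N_0\le sR+O(\eps R)$. Each translate of $B(\tilde b_0)$ is covered by $e^{O(\eps R)}$ balls of radius $e^{-R}$.
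\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
If $\cI$ is full and separated, then $\dim_HK\ge\limsup_ND_N$.
\end{proposition}

\begin{proof}
The constants in the terms $O(\eps)$ below depend only on $\cI$. Fix a small $\eps>0$, and let $N\ge|w_0|$ be as large as Lemma~\ref{lem:approx} requires. Let $0<s<D_N$, and choose a schedule with $\cE(\mathbf p,R)\ge sR$ for large $R$. Replacing its ratio $\lambda$ by a root, we may assume $\lambda\le1+\eps$. Let $q_k$ be the simple vector which the lemma assigns to $p_{\lambda^k}$.

Define $t_k$ and $n_k$ as before, with $N'$ in place of $N$. Let $\PP$ be the product measure under which the positions $(t_k,t_{k+1}]$ are filled by independent words of law $q_k$. Let $\nu_k$ be the law of $x_k=\Pi(\sigma^{t_k}\omega)$, and put
\[
I_k(b)=-\log\nu_k(x_k+B(b)).
\]
For large $R$, let $k_0$ and $k_1$ be the least indices with $t_{k_0}\ge\eps R$ and $t_{k_1}\ge t_{k_0}+2R/\chi_-$. Then $k_1-k_0$ is bounded. For $k_0\le k\le k_1$, we have $n_k=O(\eps R)$, and $R/n_k$ is bounded. We first show that
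\begin{equation}\label{eq:inprob}
\PP\big(I_{k_0}(R,\dots,R)\ge(s-O(\eps))R\big)\to1\quad\text{as }R\to\infty.
\end{equation}

\emph{Step 1: one interval.} Let $w$ be the word in positions $(t_k,t_{k+1}]$. Let $b\in\cB$ have all non-zero coordinates in $[5\chi_+n_k,R]$, and put $Q=\supp b$. With probability tending to $1$, the word $w_0$ occurs in the next interval. By \eqref{eq:marker}, $f_w^Q(O_Q)$ then contains a ball about the projection of $x_k$ whose radius is a constant times $e^{-4\chi_+n_k}$. By \eqref{eq:disjoint}, only words $w'$ with $f_{w'}^Q=f_w^Q$ contribute to $\nu_k(x_k+B(b))$. The coordinates outside $Q$ impose no restriction, so
\[
\nu_k(x_k+B(b))=\PP\{w':f_{w'}^Q=f_w^Q\}\cdot\nu_{k+1}\{y:M_w(y-x_{k+1})\in B(b)\}.
\]
By the law of large numbers, the first factor is $e^{-n_kh_Q(q_k)+o(n_k)}$ with probability tending to $1$. Since $x_{k+1}$ is independent of $w$, Proposition~\ref{prop:box} applies to the second factor.

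Apply it to the boundedly many $b$ whose coordinates are multiples of $\eps n_k$, and round any other $b$ down. With probability tending to $1$, we obtain the following for all $k\in[k_0,k_1)$ and all $b\in\cB$ with non-zero coordinates in $[6\chi_+n_k,R]$. There is $b'\in\cB$ with $b'_\alpha\le(b_\alpha-\chi_-n_k)^+$ and
\begin{equation}\label{eq:dp}
I_k(b)\ge I_{k+1}(b')+n_kh_{\supp b}(q_k)+c\big(b-b',n_k\bar\chi(q_k)\big)-O(\eps n_k).
\end{equation}

\emph{Step 2: building a path.} Start from $b_{k_0}=(R,\dots,R)$. Given $b_k$, apply \eqref{eq:dp}, and obtain $b_{k+1}\in\cB$ from $b'$ by setting to zero all coordinates below $6\chi_+n_{k+1}$. This does not increase $I_{k+1}$. It alters each coordinate at most once, so it changes the sum of the terms $c$ by $O(\eps R)$. The process has reached $0$ by the index $k_1$.

Interpolate the $b_k$ linearly, and let the path be constant on $[0,t_{k_0}]$. This path is allowed in \eqref{eq:cost}, and its initial part costs $O(\eps R)$. Summing \eqref{eq:dp} and using Lemma~\ref{lem:approx}, we get
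\[
I_{k_0}(R,\dots,R)\ge\cE(\mathbf p,R)-O(\eps R).
\]
This proves \eqref{eq:inprob}.

\emph{Step 3: all scales at once.} Put $R_l=(1+\eps)^l$. For $R=R_l$, let $G_l$ be the set of sequences which agree in positions $(t_{k_0},t_{k_1}]$ with a sequence from the event in \eqref{eq:inprob}. Each $G_l$ shares variables with boundedly many others, and $\PP(G_l)\to1$. So Lemma~\ref{lem:lll} applies to every finite family of $G_l$ with $l\ge l_0$.

Let $F\subset\R^d$ have small positive diameter $|F|$. Choose the largest $l$ with $|F|\le e^{-(1+3\chi_+\eps)R_l}$. Let $H_F$ be the set of $\omega\in G_l$ for which $f_{\omega_1\cdots\omega_{t_{k_1}}}(K)$ meets $F$. Fix the first $t_{k_0}\le2\eps R_l$ symbols. The preimage of $F$ under the corresponding map has diameter $o(e^{-R_l})$. Also, the symbols in $(t_{k_0},t_{k_1}]$ determine $x_{k_0}$ up to $e^{-2R_l}$. So all points $x_{k_0}$ which come from $H_F$ and have this prefix lie within $e^{-R_l}$ of a single point for which the bound in \eqref{eq:inprob} holds. Averaging over the prefix gives
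\[
\PP(H_F)\le e^{-(s-O(\eps))R_l}.
\]
The event $H_F$ shares variables with at most $l+O(1)$ of the events $G_{l'}$, and $2^l=e^{o(R_l)}$.

Now let $F_1,\dots,F_r$ be small open sets which cover $K$, and condition on the intersection of the corresponding events $G_l$. On this intersection, one of the events $H_{F_i}$ occurs. Lemma~\ref{lem:lll} gives $1\le\sum_i|F_i|^{s-O(\eps)}$. Since $K$ is compact, $\dim_HK\ge s-O(\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first claim follows from Propositions~\ref{prop:upper} and~\ref{prop:lower}. If all blocks are conformal, then $\chi(p^{\times N})=\chi(p)$ for $p$ on $\Sigma_1$. Also $h_Q(p^{\times N})=h_Q(p)$ by \eqref{eq:disjoint}. Thus $D_N\ge D_1$ for every $N$, and the infimum is $D_1$.
\end{proof}

\section{Explicit formulas and interpolation surfaces}

We use the following elementary fact. For $0\le u\le d_\alpha$,
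\begin{equation}\label{eq:legendre}
\sum_{i=1}^{d_\alpha}(y-\chi_{\alpha,i}(p))^+\ge uy-L_u^\alpha(p).
\end{equation}
Equality holds for $y=\chi_{\alpha,\lceil u\rceil}$ and for $y=\chi_{\alpha,\lfloor u\rfloor+1}$, with the conventions $\chi_{\alpha,0}=0$ and $\chi_{\alpha,d_\alpha+1}=\chi_++1$.

\subsection{One invariant subspace}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $s_N$ be the maximum in the statement, attained at $(u,v,p)$. For the constant schedule $p$, the two constraints and \eqref{eq:legendre} show that the integrand in \eqref{eq:cost} is at least $-u\dot b_1-v\dot b_2$. So $D_N\ge s_N$. For this schedule, the measures $\nu_k$ in the proof of Proposition~\ref{prop:lower} all equal one self-affine measure of an iterate. It is exact dimensional \cite{Feng}, so by \eqref{eq:inprob} its dimension is at least $s_N-O(\eps)$. It remains to prove that $D_N\le s$ whenever $s_N<s<d$.

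Fix a schedule. Let $H_1(t)$, $H(t)$ and $\mathbf L_u^\alpha(t)$ be the integrals over $[0,t]$ of $h_{\{1\}}$, $h_{\{1,2\}}$ and $L_u^\alpha$ along it. Define
\[
u^*=\sup\{u\in[0,d_1]:\ \mathbf L_u^1(t)\le H_1(t)\text{ for all large }t\}.
\]
Apply the definition of $s_N$ to the average of the schedule over $[0,t]$, using the concavity of entropy. We get $u^*\le s_N$. Put $u_0=(s-d_2)^+$. For $u\in[u_0,u^*]$ and $v=s-u$, the same argument applied to $((u-\eta)^+,v)$ with small $\eta$ gives
\begin{equation}\label{eq:joint}
H(t)\le\mathbf L_u^1(t)+\mathbf L_v^2(t)\quad\text{for all large }t.
\end{equation}
We also have $H_1(t)\ge\mathbf L_{u^*}^1(t)-o(t)$. If $u^*<d_1$, there is a sequence of times $T\to\infty$ with
\begin{equation}\label{eq:low}
H_1(T)\le\mathbf L_{u^*}^1(T)+o(T).
\end{equation}

Suppose first that $u^*<u_0$. Let $b_2$ descend to $0$ very fast, and let $b_1$ descend at speed $\chi_{1,\lfloor u^*\rfloor+1}$. Choose $R$ so that $b_1$ reaches $0$ at a time from \eqref{eq:low}. The cost is at most $(d_2+u^*+o(1))R\le sR$.

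Now let $u^*\ge u_0$. For $u\in[u_0,u^*]$ and $v=s-u$, consider two pairs of speeds for $(b_1,b_2)$:
\[
(+)\quad(\chi_{1,\lceil u\rceil},\ \chi_{2,\lfloor v\rfloor+1}),\qquad\qquad
(-)\quad(\chi_{1,\lfloor u\rfloor+1},\ \chi_{2,\lceil v\rceil}).
\]
Both give equality in \eqref{eq:legendre}. Let $g_u^\pm(t)$ be the resulting change of $b_1-b_2$ over $[0,t]$. Then $g_{u_0}^+\ge0$. For small $\eta>0$, we have $g_{u-\eta}^+=g_u^+$ and $g_{u+\eta}^+=g_u^-$ whenever the left sides are defined. So there is a largest $u\in[u_0,u^*]$ for which $g_u^+$ is bounded below. A fast initial descent of $b_2$ by a constant $C$ costs $O(1)$. After it, we need only keep the change of $b_1-b_2$ at least $-C$.

\emph{Case 1: $g_u^-$ is unbounded below.} Let $g_u^+\ge-C$. Choose a large $T$ at which $g_u^-$ attains its minimum over $[0,T]$, with $g_u^-(T)<-C$. Use the speeds $(+)$ on $[0,t]$ and $(-)$ on $[t,T]$. By continuity, we can choose $t$ with
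\[
g_u^+(t)+g_u^-(T)-g_u^-(t)=-C.
\]
By the choice of $T$, the path stays in $\cB$. For a suitable $R$, which tends to infinity with $T$, both coordinates vanish at time $T$. By \eqref{eq:joint}, the cost is at most
\[
sR+H(T)-\mathbf L_u^1(T)-\mathbf L_v^2(T)+O(1)\le sR+O(1).
\]

\emph{Case 2: $g_u^-$ is bounded below.} Then $u=u^*$ by maximality, and $u<d_1$ by our convention for $\chi_{1,d_1+1}$. Use the speeds $(-)$, and choose $R$ so that $b_1$ vanishes at a time $T$ from \eqref{eq:low}. Then $b_2$ vanishes at some $T'\le T$. The cost is at most
\[
sR+(H_1-\mathbf L_u^1)(T)+(H-H_1-\mathbf L_v^2)(T')+O(1).
\]
The first bracket is at most $o(R)$. By \eqref{eq:joint}, the second is at most $(\mathbf L_u^1-H_1)(T')\le o(R)$.

In every case, $\liminf_R\cE(\mathbf p,R)/R\le s$.
\end{proof}

\subsection{The affinity dimension}
Let $\Phi^s=\sigma_1\cdots\sigma_{\lfloor s\rfloor}\sigma_{\lfloor s\rfloor+1}^{s-\lfloor s\rfloor}$ be the singular value function. For $s<\min\{d,\dim_{\rm aff}\cI\}$, submultiplicativity gives $\sum_{w\in\Sigma_N}\Phi^s(M_w)\ge1$ for every $N$, in any linear coordinates \cite{Fal}.

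\begin{proof}[Proof of Theorem~\ref{thm:aff}]
Every non-empty lower set $Q$ contains a minimal $\alpha$. Intersecting $\{x\in X_Q:x_\alpha\in O_{\{\alpha\}}\}$ with a large open ball shows that $\cI$ is separated. Moreover, $Nh_Q(p)$ is the entropy of $p$.

Take $s$ as above. Rescale the blocks so that the off-diagonal entries tend to $0$. In the limit, $\sum_w\Phi^s(\bigoplus_\alpha A_w^\alpha)\ge1$. Each term equals $\prod_\alpha\Phi^{s_\alpha}(A_w^\alpha)$ for one of boundedly many vectors $(s_\alpha)$ with $0\le s_\alpha\le d_\alpha$ and $\sum s_\alpha=s$. So for one such vector, the sum of these products over $w\in\Sigma_N$ is bounded below independently of $N$. Choose $p_w$ proportional to them. Then
\[
h_Q(p)\ge\sum_\alpha L_{s_\alpha}^\alpha(p)-O(1/N)\quad\text{for }Q\ne\emptyset.
\]
By \eqref{eq:legendre}, the integrand in \eqref{eq:cost} for the constant schedule $p$ is at least $-\sum s_\alpha\dot b_\alpha-O(1/N)$. Integrating over $[0,R/\chi_-]$ gives $D_N\ge s-O(1/N)$. Theorem~\ref{thm:main} and Falconer's upper bound for the box dimension finish the proof.
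\end{proof}

\subsection{Surfaces}

\begin{proof}[Proof of Corollary~\ref{cor:fis}]
Take $X_1=\R^2$, $X_2=\R$ and $1\prec2$. The $U_i$ are distinct and satisfy the SOSC with the open triangle. Let $A_i$ be their linear parts. Since $\sum|s_i\det A_i|<1$, the affinity dimension is less than $3$. By Theorem~\ref{thm:aff}, it suffices to check fullness. Let $Y$ be the set of $\theta\in\R^2$ for which the shear $(x,z)\mapsto(x,z+\langle\theta,x\rangle)$ belongs to $G$. It is a Zariski closed subgroup, hence a linear subspace, and it is invariant under all $A_i^T$.

(a) The Zariski closure of the group generated by the $A_i$ contains $SL_2(\R)$. Taking commutators shows that the block diagonal image of $G$ contains $SL_2(\R)\times\{1\}$. By irreducibility, $Y$ is $0$ or $\R^2$. If $Y=0$, then $G$ is isomorphic to that image and is reductive. The vertical line would then have an invariant complement, contrary to the hypothesis. This proves (F1).

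For (F2), choose a word $v$ such that $A_v$ has eigenvalues with $|\mu_1|>|\mu_2|$. Let $P$ be the spectral projection for $\mu_1$, and put $t_w=\operatorname{tr}(PA_w)$. The semigroup is Zariski dense in $G$, so some word $w$ satisfies
\[
t_w\,(t_w^2-s_w^2)\,\big((\det A_w)^2-t_w^2s_w^2\big)\ne0.
\]
As $n\to\infty$, the eigenvalues of $M_v^nM_w$ are asymptotic to $\mu_1^nt_w$, $\mu_2^n\det A_w/t_w$ and $s_v^ns_w$. Their moduli are distinct for large $n$.

(b) Both blocks are conformal. The map of the corner at the origin has $M_1=\operatorname{diag}(1/N,1/N,s_1)$, which gives (F2). The commutator $M_1M_iM_1^{-1}M_i^{-1}$ is the shear with
\[
\theta=(Ns_1-1)(A_i^T)^{-1}a_i .
\]
The vector $(A_i^T)^{-1}a_i$ is the gradient, on the $i$th cell, of the piecewise linear interpolant of the data. These gradients span $\R^2$. Otherwise the interpolant would be constant on a family of parallel lines, and it would vanish identically because it vanishes on the boundary. Thus $Y=\R^2$, which is (F1). The value of the affinity dimension is computed in \cite[Section 4]{BV}.
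\end{proof}

\end{document}
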